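\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title[Spatial $E_0$-semigroups]{A normal form for all spatial $E_0$-semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every spatial $E_0$-semigroup comes from a boundary weight map, but the
positivity conditions on these maps have been solved only in special cases.
We describe all spatial $E_0$-semigroups by data that satisfy no algebraic
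relations. A cascade is an arbitrary sequence of unitaries
$V_n: H_n \to \bigoplus_{k \geq 0} H_{n+1} \otimes (\ell^2 \otimes H_{n+1})^{\otimes k}$.
We prove that the category of product systems with a normalized unit is
equivalent to the category of cascades obeying one growth condition. In type
II$_0$, this gives a complete cocycle conjugacy invariant together with its
exact range. We then show that every cascade is generated by a sequence of
finite matrices with orthonormal columns, and we express cocycle conjugacy in
type II$_0$ as a recursion on finite matrices. As applications, we deform every
type II$_0$ $E_0$-semigroup into a continuum of non-cocycle conjugate ones with
the same gauge group and random set, and we realize the isometry group of any
locally compact separable metric space as a gauge group modulo scalars.
\end{abstract}

\maketitle

\section{Introduction}

An $E_0$-semigroup is a weakly continuous one-parameter semigroup $\alpha$ of
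unital $*$-endomorphisms of $B(H)$. The basic problem about these objects is to
classify them up to cocycle conjugacy. Arveson (\cite{arv}) showed that this
amounts to classifying their product systems, which are continuous tensor
products of Hilbert spaces. One calls $\alpha$ spatial if it has a unit, meaning
a strongly continuous semigroup $\{U_t\}$ with $\alpha_t(A)U_t=U_tA$ for all
$A$. It has type I if the units generate the product system, type II if units
exist but do not generate it, and type III otherwise. The supply of units is
measured by an index, written as a subscript, and the index is a complete
invariant in type I.

Type II is far larger (\cite{typeII}, \cite{tsi}), and two general theories of
it are available. Powers (\cite{powers}) obtained every spatial $E_0$-semigroup,
up to cocycle conjugacy, from a boundary weight map $\omega$ over a Hilbert space
$K$. The maps $\omega_t(I+\hat{\Lambda}\omega_t)^{-1}$ must be completely
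positive contractions for all $t>0$, and in index zero cocycle conjugacy is
detected by hyper maximal $q$-corners. Jankowski produced solutions from boundary
weight doubles $(\phi,\nu)$ in \cite{jan1}, and in \cite{jan2} he classified
those with $\phi$ of rank one and $\nu$ a fixed weight given by a single vector.
Jankowski, Markiewicz, and Powers (\cite{jmp}) later classified the $q$-pure
solutions with $\dim K<\infty$, and singled out infinite-dimensional $K$ as the
next problem. The second theory is due to Liebscher (\cite{lie}), who extended
Tsirelson's constructions by writing every spatial product system as a direct
integral over a random closed set. There the measure type must factorize and the
fibres must carry an associative product. In both theories, therefore, the data
are bound by nonlinear conditions. Arveson remarked in \cite{four} that it is not
understood how a type II product system is put together from its type I part and
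other data.

We give a description that is free of such conditions, and we obtain three main
results. First, product systems with a normalized unit are equivalent, as a
category, to summable cascades (Theorem \ref{equiv}). A cascade is an arbitrary
sequence of unitaries of the form shown in the abstract, and summability is a
bound on the growth of the number of tensor factors. Second, every cascade is
generated by a sequence of finite matrices with orthonormal columns (Theorem
\ref{finite}). Thus every spatial $E_0$-semigroup is approximately
finite-dimensional, whatever the dimension of $K$. Third, cocycle conjugacy
classes of type II$_0$ correspond bijectively to isomorphism classes of perfect
summable cascades, and two sequences of matrices give the same class exactly when
an explicit matrix recursion has a suitable solution (Theorem \ref{class}). We
use that recursion to construct a family of non-cocycle conjugate
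$E_0$-semigroups through every $E_0$-semigroup of type II$_0$ (Theorem
\ref{deform}), and to realize a large class of Polish groups as gauge groups
(Theorem \ref{gauge}). For earlier computations of gauge groups in type II$_0$,
see \cite{app} and \cite{jm}.

The idea is to cut the Tsirelson--Liebscher random set at every gap longer than
$2^{-n}$. Multiplication then becomes concatenation of tensors, so associativity
is automatic. The cutoff is modeled on Powers' generalized boundary
representation, and the resulting freeness is analogous to the Loday--Ronco
theorem on infinitesimal bialgebras (\cite{lr}). Proposition \ref{corners} adapts
the lifting of morphisms from inclusion systems due to Bhat and Mukherjee
(\cite{bm}), and similar inductive limits along trees appear in Jones' work
\cite{jones}. The proof of Theorem \ref{finite} is a perturbation argument of the
kind familiar from Glimm's and Bratteli's work on AF algebras.

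\section{Background}

All Hilbert spaces are separable. Statements about commuting self-adjoint
operators, or about a projection-valued measure, are to be read almost everywhere
on the spectrum.

\subsection{Product systems}
A product system is a measurable family $E=\{E_t\}_{t>0}$ of nonzero Hilbert
spaces with an associative measurable product that induces unitaries
$E_s\otimes E_t\to E_{s+t}$. The product system of $\alpha$ is
$$E_t=\{T\in B(H): \alpha_t(A)T=TA \text{ for all } A\in B(H)\}.$$
Two $E_0$-semigroups on infinite-dimensional spaces are cocycle conjugate if and
only if their product systems are isomorphic, and the gauge group of $\alpha$ is
the automorphism group of $E$ (\cite{arv}, \cite{book}).

\begin{defn}
A \emph{pointed product system} $(E,u)$ is a product system with a normalized
unit, that is, a measurable section with $\|u_t\|=1$ and $u_{s+t}=u_su_t$. A
\emph{morphism} from $(E,u)$ to $(E',u')$ is a family of contractions
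$\theta_t:E_t\to E_t'$ such that $\theta_{s+t}(xy)=\theta_s(x)\theta_t(y)$ and
$\theta_tu_t=u_t'$.
\end{defn}

The adjoint of a morphism is a morphism. A \emph{root} of $u$ is a measurable
section $r$ with $r_t\perp u_t$ and $r_{s+t}=r_su_t+u_sr_t$. We will compute the
index from the following result of Bhat, Lindsay, and Mukherjee (\cite{blm}):

\begin{thm}\label{roots}
The roots of $u$ form a Hilbert space with norm $\|r_1\|$, and its dimension is
the index of $E$.
\end{thm}

In type II$_0$ the only normalized units are $e^{i\lambda t}u_t$
($\lambda\in\R$), and multiplication by $e^{i\lambda t}$ is an automorphism. Hence
two such systems are isomorphic if and only if they are isomorphic as pointed
systems, and the gauge group is $\R\times G_0(\alpha)$, where
$G_0(\alpha)=\Aut(E,u)$. We give $G_0(\alpha)$ the topology of strong convergence
on each $E_t$.

\subsection{The random set of a unit}
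Let $(E,u)$ be pointed. For $a<b$, let $\E[a,b]$ be a copy of $E_{b-a}$, included
in $\E[a',b']$ by $x\mapsto u_{a-a'}xu_{b'-b}$ when $[a,b]\subset[a',b']$. The
inductive limit $\E$ contains a vector $\Omega$ representing $u$. It carries a
group of translations $\tau_t$, which is measurable and therefore strongly
continuous. If $b\leq c$, we can multiply $\E[a,b]$ by $\E[c,d]$, and $\Omega$ is
an identity for this product. Morphisms are the same as contractions
$\Theta:\E\to\E'$ that preserve $\Omega$, translations, the subspaces $\E[a,b]$,
and products. In particular, morphisms are automatically measurable.

The next result is Theorem 1 in the arXiv version of \cite{lie}, applied to each
$\E[a,b]$ (see also \cite{tsi}).

\begin{thm}\label{random}
There is a unique projection-valued measure on the Borel space of compact sets
$Z\subset\R$, acting on $\E$, for which the spectral subspace of
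$\{Z\cap[a,b]=\emptyset\}$ is the closed span of the products
$\E[a',a]\,\E[b,b']$ with $a'<a<b<b'$.
\end{thm}

We record its immediate properties. By uniqueness, $\tau_t$ translates $Z$, and
multiplication $\E[a,b]\otimes\E[b,c]\to\E[a,c]$ carries $Z_1\cup Z_2$ to $Z$. By
continuity of $\tau$, the projection of $\{Z\cap[t-\delta,t+\delta]=\emptyset\}$
increases to $I$ as $\delta\to0$. Thus a fixed point $t$ almost never lies in
$Z$, and $Z$ has Lebesgue measure zero by Fubini's theorem. Finally, $\C\Omega$
and $\E[a,b]$ are the spectral subspaces of $\{Z=\emptyset\}$ and
$\{Z\subset[a,b]\}$.

\subsection{Seeds and cascades}
Put $\eps_0=\infty$ and $\eps_n=2^{-n}$ for $n\geq1$. For a Hilbert space $H$ and
$n\leq m$, let
$$\T_{n,m}(H)=\bigoplus_{k\geq1}H\otimes\big(L^2(\eps_m,\eps_n)\otimes H\big)^{\otimes(k-1)},
\qquad \T_n=\T_{n,n+1}.$$
The $k$th summand is said to have \emph{degree} $k$. We think of its vectors as
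strings of $k$ letters separated by gaps, and we denote the gap variables by
$g_1,\ldots,g_{k-1}$. Cutting a string at the gaps larger than $\eps_m$ gives an
identification
$$\T_{n,p}(H)=\T_{n,m}(\T_{m,p}(H)) \qquad (n\leq m\leq p).$$
For a contraction $A$, let $\T_{n,m}(A)$ apply $A$ to every letter and leave the
gaps alone. This operation preserves products, adjoints, and norms. If $A$ and
$B$ are contractions and $\zeta$ has degree at most $r$, then
\begin{equation}\label{lip}
\|\T_{n,m}(A)\zeta-\T_{n,m}(B)\zeta\|\leq r\|A-B\|\,\|\zeta\|.
\end{equation}
We fix an orthonormal basis of each $L_n=L^2(\eps_{n+1},\eps_n)$ and use it to
identify $L_n$ with $\ell^2$. The following definition then makes no reference to
the real line.

\begin{defn}
A \emph{seed} $v$ is a sequence of Hilbert spaces $K_n$ and isometries
$v_n:K_n\to\T_n(K_{n+1})$, $n\geq0$. It is \emph{finite} if each $K_n$ is
finite-dimensional and each $v_n$ involves only finitely many degrees and
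finitely many basis vectors of $L_n$.

A \emph{cascade} $V$ is a sequence of Hilbert spaces $H_n$ and unitaries
$V_n:H_n\to\T_n(H_{n+1})$. A \emph{morphism} from $V$ to $V'$ is a sequence of
contractions $A_n:H_n\to H_n'$ with $V_n'A_n=\T_n(A_{n+1})V_n$.
\end{defn}

A finite seed is simply a sequence of finite matrices with orthonormal columns,
and an isomorphism of cascades is a unitary change of basis in each $H_n$. For
any seed, define $v_{n,m}:K_n\to\T_{n,m}(K_m)$ by $v_{n,n}=I$ and
$v_{n,m+1}=\T_{n,m}(v_m)v_{n,m}$. Then $v_{n,p}=\T_{n,m}(v_{m,p})v_{n,m}$.

For a cascade, we use $V_n^*$ on the degree one summand to regard $H_{n+1}$ as a
subspace of $H_n$, and we write
$$H=H_0,\qquad H_\infty=\bigcap_m H_m,\qquad W_m=V_{0,m}:H\to\T_{0,m}(H_m).$$
The restriction of $W_m$ to $H_n$ is $V_{n,m}$. A morphism is the same as a single
contraction $A=A_0$ such that, for all $m$,
\begin{equation}\label{morph}
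AH_m\subset H_m' \quad\text{and}\quad W_m'A=\T_{0,m}(A|_{H_m})W_m.
\end{equation}
Let $N_m$ and $D_m$ be the operators on $H$ that $W_m$ carries to the degree $k$
and to $g_1+\cdots+g_{k-1}$. For $p\geq m$, the unitary $W_p$ carries $N_m-1$ and
$D_m$ to the number and the sum of the gap variables exceeding $\eps_m$. Hence all
of these operators commute, and they increase with $m$. Note that
$H_m=\ker(N_m-1)$.

\begin{defn}
A cascade is \emph{summable} if $\sum_m2^{-m}N_m<\infty$ almost everywhere. It is
\emph{perfect} if $H\neq0$ and $H_\infty=0$.
\end{defn}

\section{Our results}

We first assign a length to each letter. If $D$ is a positive self-adjoint
operator on the space of letters, let $d_i$ denote $D$ acting on the $i$th letter
of a string, and let
$$\bar D=d_1+g_1+d_2+\cdots+g_{k-1}+d_k$$
be the total length of the string.

\begin{lem}\label{length}
A cascade is summable if and only if $D=\sup_mD_m$ is finite almost everywhere.
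In that case each $H_m$ reduces $D$, $\ker D=H_\infty$, and $W_mDW_m^*=\bar D$.
\end{lem}

\begin{proof}
For $m\geq1$ we have
$$2^{-m-1}(N_{m+1}-N_m)\leq D_{m+1}-D_m\leq2^{-m}(N_{m+1}-N_m).$$
Since $N_0=1$, we also have
$\sum_m2^{-m}N_m=2+\sum_m2^{-m}(N_{m+1}-N_m)$. This proves the first assertion.
The operator $D$ commutes with $N_m$, and $\ker D_m=H_m$. For $p\geq m$, the
equation $W_p=\T_{0,m}(W_p|_{H_m})W_m$ shows that $W_mD_pW_m^*$ is the sum of the
gap variables and of $D_p$ acting on each letter. Now let $p\to\infty$.
\end{proof}

Next we place strings on the real line. Suppose that $D$ is any positive
self-adjoint operator on a Hilbert space $H$, with reducing subspaces
$H=H_0\supset H_1\supset\cdots$. Put $\cC=L^2(\R)\otimes H$ and
$\cC_m=L^2(\R)\otimes H_m$. Let $X$ be multiplication by the real variable, and
let $Y=X+D$. For a compact interval $\Delta$, let $\cC[\Delta]$ be the spectral
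subspace where $[X,Y]\subset\Delta$.

Write $\F(\cC)=\C\Omega\oplus\bigoplus_{k\geq1}\cC^{\otimes k}$. Let
$\cS_m\subset\F(\cC_m)$ be the spectral subspace where $X_{i+1}-Y_i>\eps_m$ for
all $i$. It contains $\Omega$ and $\cC_m$. Put
$\cS_m[\Delta]=\cS_m\cap\F(\cC[\Delta])$, and write $\Delta<_m\Delta'$ if
$\min\Delta'-\max\Delta>\eps_m$. In that case $\cC[\Delta]\perp\cC[\Delta']$, so
concatenation of tensors is an isometry from
$\cS_m[\Delta]\otimes\cS_m[\Delta']$ into $\cS_m$. We denote it by $\otimes$.

An \emph{$m$-tensor} is a vector $\xi_1\otimes\cdots\otimes\xi_k$ with
$\xi_i\in\cC_m\cap\cC[\Delta_i]$ and $\Delta_1<_m\cdots<_m\Delta_k$. Using
intervals with rational endpoints, we see that $\Omega$ and the $m$-tensors are
total in $\cS_m$. Likewise, $\Omega$ and the $m$-tensors with all
$\Delta_i\subset\Delta$ are total in $\cS_m[\Delta]$.

Diagonalizing $D$, define a unitary $S$ on each $\cC^{\otimes k}$ by the
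substitution
$$(SF)(x_1,\ldots,x_k)=F(x_1,\ x_2-x_1-d_1,\ \ldots,\ x_k-x_{k-1}-d_{k-1}).$$
We regard $L^2(\R)\otimes\T_{0,m}(H_m)$ as a subspace of $\F(\cC)$, with real
variables $(x,g_1,\ldots,g_{k-1})$. Then $S$ maps it onto $\cS_m\ominus\C\Omega$.
It carries $x$ to $X_1$, $g_i$ to $X_{i+1}-Y_i$, and $x+\bar D$ to $Y_k$. It also
carries translation in $x$ to simultaneous translation of all factors.

\begin{lem}\label{regroup}
Let $U:H_m\to\T_m(H_{m+1})$ be a unitary with $UDU^*=\bar D$, and put
$\tilde U=S(I\otimes U)$. Then $\tilde U$ maps $\cC_m\cap\cC[\Delta]$ into
$\cS_{m+1}[\Delta]$, and for every $m$-tensor we have
$$S\big(I\otimes\T_{0,m}(U)\big)S^*(\xi_1\otimes\cdots\otimes\xi_k)
=\tilde U\xi_1\otimes\cdots\otimes\tilde U\xi_k.$$
\end{lem}

\begin{proof}
The first claim holds because $\tilde U$ carries $X$ and $Y$ to the left end of
the first letter and the right end of the last letter. Let $S'$ be the
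substitution formed from the space $\T_m(H_{m+1})$ and the operator $\bar D$.
Since $U$ intertwines $D$ and $\bar D$, the operator $(I\otimes U)^{\otimes k}$
intertwines $S$ and $S'$. The left side is therefore
$$SS'^*\big((I\otimes U)\xi_1\otimes\cdots\otimes(I\otimes U)\xi_k\big).$$
It suffices to check that $S=(S\otimes\cdots\otimes S)S'$ on strings made of $k$
substrings of prescribed degrees. The substitution $S'$ places the $i$th
substring at $x$ plus the lengths of all letters and gaps preceding that
substring. The $i$th copy of $S$ then adds, for each letter, the lengths of the
letters and gaps preceding it within the substring. Each letter ends up at $x$
plus the lengths of all letters and gaps preceding it, which is where $S$ places
it.
\end{proof}

\begin{prop}\label{construct}
Each summable cascade $V$ determines a spatial $E_0$-semigroup $\alpha^V$ with a
pointed product system $E^V$, for which $\E=\C\Omega\oplus\cC$ and
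$\E[\Delta]=\C\Omega\oplus\cC[\Delta]$. The product is given by
\begin{equation}\label{product}
\xi\eta=J_m^*(J_m\xi\otimes J_m\eta)\qquad
(\xi\in\E[\Delta],\ \eta\in\E[\Delta'],\ \Delta<_m\Delta'),
\end{equation}
where $J_m=1\oplus S(I\otimes W_m)$.
\end{prop}

\begin{proof}
Take $D$ from Lemma \ref{length}, define $\E$ and $\E[\Delta]$ as stated, and let
$\tau_t$ fix $\Omega$ and translate $L^2(\R)$. The map $J_m$ is a unitary from
$\E$ onto $\cS_m$. It intertwines translations, is the identity on $\cC_m$, and
maps $\E[\Delta]$ onto $\cS_m[\Delta]$.

By Lemma \ref{regroup} with $U=V_m$, the operator $J_{m+1}J_m^*$ sends an
$m$-tensor $\xi_1\otimes\cdots\otimes\xi_k$ to
$J_{m+1}\xi_1\otimes\cdots\otimes J_{m+1}\xi_k$. It therefore respects
concatenation, and \eqref{product} does not depend on $m$. The product is
associative, commutes with translations, has identity $\Omega$, and is isometric
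on $\E[\Delta]\otimes\E[\Delta']$, because concatenation has these properties.
Since $X$ and $Y$ have no eigenvalues, it extends by continuity to associative
isometries
$$\E[a,b]\otimes\E[b,c]\to\E[a,c].$$

We claim that these isometries are onto. Let $Q_m$ be the projection on $\E$ that
$J_m$ carries to the condition that some $[X_i,Y_i]$ meets
$[b-\eps_m,b+\eps_m]$. If $\zeta\in\E[a,c]$ and $m$ is large, then
$J_m(I-Q_m)\zeta$ lies in $\cS_m[a,b-\eps_m]\otimes\cS_m[b+\eps_m,c]$, so
$(I-Q_m)\zeta$ is in the range. Thus we need only show that $Q_m\to0$ strongly.
For fixed letter lengths and gaps, the set of $x$ for which the condition holds
has measure at most $\sum_id_i+2k\eps_m$. Hence for bounded $f\in L^2(\R)$ and
$\xi\in H$,
$$\|Q_m(f\otimes\xi)\|^2\leq
\Big(\xi,\ \min\big\{\|f\|_2^2,\ \|f\|_\infty^2(D-D_m+2\eps_mN_m)\big\}\,\xi\Big).$$
Summability gives $D-D_m\to0$ and $\eps_mN_m\to0$, so the claim follows from
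dominated convergence.

Let $\E_+$ be the closure of $\bigcup_c\E[0,c]$. By the claim,
$\xi\otimes\eta\mapsto\xi\,\tau_t\eta$ extends to a unitary from
$\E[0,t]\otimes\E_+$ onto $\E_+$. Define
$$\alpha^V_t(B)(\xi\,\tau_t\eta)=\xi\,\tau_t(B\eta)\qquad(B\in B(\E_+)).$$
These are normal unital $*$-endomorphisms, and they form a semigroup by
associativity. Since $\alpha_t^V(B)\tau_t=\tau_tB$ on $\E_+$, we have
$\alpha^V_t(B)\to B$ strongly as $t\to0$. The predual semigroup is then weakly
continuous at $0$, hence strongly continuous, so $\alpha^V$ is an
$E_0$-semigroup. Its intertwiners at time $t$ are exactly the operators
$\eta\mapsto\xi\,\tau_t\eta$ with $\xi\in\E[0,t]$, and $\xi=\Omega$ gives a
normalized unit. This identifies its pointed product system with the one
described.
\end{proof}

\begin{prop}\label{onto}
Every pointed product system is isomorphic to $E^V$ for some summable cascade
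$V$.
\end{prop}

\begin{proof}
Let $Z$ be the random set of Theorem \ref{random}. On $\cC=\E\ominus\C\Omega$, put
$X=\min Z$ and $Y=\max Z$. Since $\tau_t^*X\tau_t=X+t$, the Stone--von Neumann
theorem lets us write $\cC=L^2(\R)\otimes H$, with $X$ the real variable and
$\tau_t$ translation. A translation invariant function of $Z$ commutes with both,
so it acts on $H$ alone. In particular $Y=X+D$ for a positive self-adjoint
operator $D$ on $H$.

A \emph{gap} of $Z$ is a bounded component of $\R\setminus Z$. Call $Z$ an
\emph{$m$-cluster} if it is nonempty and has no gap longer than $\eps_m$. The
spectral subspace of the $m$-clusters has the form $\cC_m=L^2(\R)\otimes H_m$. We
may now use the notation introduced before Lemma \ref{regroup}, and we have
$\E[\Delta]=\C\Omega\oplus\cC[\Delta]$.

Fix $m$ and $k\geq1$. The space $\cS_m\cap\cC^{\otimes k}$ is the spectral
subspace of the set $B$ of tuples $(Z_1,\ldots,Z_k)$ of $m$-clusters with
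$\min Z_{i+1}-\max Z_i>\eps_m$. Taking unions is a Borel isomorphism from $B$ onto
the set $B'$ of nonempty compact sets with exactly $k-1$ gaps longer than
$\eps_m$. For disjoint intervals $\Delta_1,\ldots,\Delta_k$ in increasing order,
multiplication is a unitary from $\bigotimes_i\cC[\Delta_i]$ onto the spectral
subspace of
$$\{Z:\ Z\subset\textstyle\bigcup_i\Delta_i,\ \ Z\cap\Delta_i\neq\emptyset\text{ for all }i\},$$
and it carries $Z_1\cup\cdots\cup Z_k$ to $Z$. Any two of these unitaries agree on
the intersection of their domains, which is the tensor product belonging to the
intersected intervals. Partition $B$ into countably many Borel sets, each
contained in a set of the form $\{Z_i\subset\Delta_i\text{ for all }i\}$.
Multiplication maps the spectral subspace of each piece onto that of its image,
and the images partition $B'$.

Summing over the pieces and over $k$, and fixing $\Omega$, we obtain a unitary
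$M_m:\cS_m\to\E$ which sends every $m$-tensor $\xi_1\otimes\cdots\otimes\xi_k$ to
$\xi_1\cdots\xi_k$. It intertwines translations and carries $\bigcup_iZ_i$ to
$Z$. By associativity,
\begin{equation}\label{mult}
M_m(\zeta\otimes\zeta')=(M_m\zeta)(M_m\zeta')\qquad
(\zeta\in\cS_m[\Delta],\ \zeta'\in\cS_m[\Delta'],\ \Delta<_m\Delta').
\end{equation}

The unitary $M_mS$ from $L^2(\R)\otimes\T_{0,m}(H_m)$ onto $L^2(\R)\otimes H$
intertwines the variable $x$ and its translations. It therefore equals
$I\otimes W_m^*$ for a unitary $W_m:H\to\T_{0,m}(H_m)$, and $W_0=I$. This unitary
carries $D$ to $\bar D$, and it carries the successive lengths of the gaps of $Z$
longer than $\eps_m$ to $g_1,\ldots,g_{k-1}$. Consequently $W_{m+1}$ maps $H_m$
onto $\T_m(H_{m+1})$. Let $V_m$ be this restriction, so that $V$ is a cascade.

On $\cC_m$ we have $S(I\otimes V_m)=M_{m+1}^*$. Lemma \ref{regroup} and
\eqref{mult} show that
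$$M_{m+1}S\big(I\otimes\T_{0,m}(V_m)\big)S^*=M_m$$
on $m$-tensors. Hence $W_{m+1}=\T_{0,m}(V_m)W_m$, so $W_m=V_{0,m}$. It follows
that $D_m$ is the total length of the gaps of $Z$ longer than $\eps_m$. Since $Z$
has Lebesgue measure zero, $\sup_mD_m=D$. By Lemma \ref{length}, $V$ is summable,
and the construction of Proposition \ref{construct} returns the given space $\E$,
with its translations and its subspaces $\E[\Delta]$. Moreover $J_m=M_m^*$, so the
two products agree by \eqref{product}, \eqref{mult}, and continuity.
\end{proof}

We can now prove the structure theorem.

\begin{thm}\label{equiv}
The assignments $V\mapsto E^V$ and $A\mapsto1\oplus(I\otimes A)$ define an
equivalence from the category of summable cascades to the category of pointed
product systems. The equivalence preserves adjoints, and the index of $E^V$ is
$\dim H_\infty$.
\end{thm}

\begin{proof}
Let $A$ be a morphism from $V$ to $V'$, and put $\Theta=1\oplus(I\otimes A)$. By
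\eqref{morph}, $A$ intertwines $D_m$ with $D_m'$, hence $D$ with $D'$. Thus
$\Theta\E[\Delta]\subset\E'[\Delta]$, and $(I\otimes A)^{\otimes k}$ intertwines
the two substitutions. We can therefore rewrite \eqref{morph} as
\begin{equation}\label{fock}
\Theta\cC_m\subset\cC_m' \quad\text{and}\quad J_m'\Theta=\F(I\otimes A)J_m,
\end{equation}
where $\F(I\otimes A)$ acts on every tensor factor. By \eqref{product}, $\Theta$ is
multiplicative, so it is a morphism. It clearly determines $A$.

Conversely, let $\Theta$ be a morphism from $E^V$ to $E^{V'}$. Since $\Theta^*$ is
also a morphism, $\Theta$ intertwines the projections onto $\E[\Delta]$ and
$\E'[\Delta]$. It therefore intertwines $X$ and $Y$, as well as the translations.
Hence $\Theta=1\oplus(I\otimes A)$ for a contraction $A$ that intertwines $D$ and
$D'$.

By \eqref{product}, $J_m^*$ sends each $m$-tensor to the product of its factors,
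and $\cC\ominus\cC_m$ is the closed span of the products
$\cC[\Delta]\,\cC[\Delta']$ with $\Delta<_m\Delta'$. As $\Theta^*$ preserves such
products, we have $\Theta\cC_m\subset\cC_m'$. Multiplicativity of $\Theta$ now
gives $J_m'\Theta J_m^*=\F(I\otimes A)$ on $m$-tensors. This is \eqref{fock}, so $A$
is a morphism of cascades. Together with Proposition \ref{onto}, this proves the
equivalence.

A root is a measurable family $r_t\in\cC[0,t]$ with $r_{s+t}=r_s+\tau_sr_t$. For
every $n$, the vector $r_t=\sum_{j<n}\tau_{jt/n}r_{t/n}$ lies in the spectral
subspace $D\leq t/n$. Hence $r_t\in L^2(0,t)\otimes H_\infty$. The root equation
says that the $r_t$ are the restrictions of one function on $(0,\infty)$ that is
invariant under translations, and so is constant. Thus the roots are exactly the
families $1_{(0,t)}\otimes h$ with $h\in H_\infty$, and Theorem \ref{roots} gives
the index.
\end{proof}

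The spaces in a nonzero cascade are infinite-dimensional. In order to compute, we
pass to seeds. We say that a seed $v$ \emph{generates} a cascade $V$ if there are
isometries $\iota_n:K_n\to H_n$ with
\begin{equation}\label{embed}
V_n\iota_n=\T_n(\iota_{n+1})v_n
\end{equation}
such that the ranges of the isometries $\iota_{0,m}$ have dense union in $H$, where
$$\iota_{n,m}=V_{n,m}^*\T_{n,m}(\iota_m):\T_{n,m}(K_m)\to H_n.$$
Equation \eqref{embed} gives $\iota_{n,m}=\iota_{n,m+1}\T_{n,m}(v_m)$. Thus these
ranges increase with $m$, and $\iota_n=\iota_{n,m}v_{n,m}$. Taking the degree one
part of $W_n\iota_{0,m}=\T_{0,n}(\iota_{n,m})$, we see that for every $n$ the
ranges of the $\iota_{n,m}$ have dense union in $H_n$.

\begin{defn}
A \emph{corner} from a seed $v$ to a seed $v'$ is a sequence of contractions
$a_n:K_n\to K_n'$ such that
\begin{equation}\label{rec}
a_n=v_n'^*\,\T_n(a_{n+1})\,v_n\qquad(n\geq0).
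\end{equation}
The corner is \emph{isometric} if
\begin{equation}\label{iso}
\lim_{m\to\infty}\|\T_{n,m}(a_m)v_{n,m}\xi\|=\|\xi\|\qquad(n\geq0,\ \xi\in K_n),
\end{equation}
and it is \emph{unitary} if both it and the corner $(a_n^*)$ are isometric.
\end{defn}

The individual terms $a_n$ of a unitary corner need not be unitary.

\begin{prop}\label{corners}
Every seed generates a cascade, which is unique up to isomorphism. If $v$ and $v'$
generate $V$ and $V'$, then the formula $a_n=\iota_n'^*A_n\iota_n$ defines a
bijection from the morphisms $V\to V'$ onto the corners from $v$ to $v'$. A
morphism is isometric (respectively, unitary) if and only if its corner is.
\end{prop}

\begin{proof}
Let $H_n$ be the inductive limit of the spaces $\T_{n,m}(K_m)$ along the isometries
$\T_{n,m}(v_m)$. The identities $\T_{n,m}(K_m)=\T_n(\T_{n+1,m}(K_m))$ are compatible
with these isometries. They give unitaries $V_n:H_n\to\T_n(H_{n+1})$, and $v$
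generates $V$.

If $A$ is a morphism and $a_n=\iota_n'^*A_n\iota_n$, then
\begin{equation}\label{compress}
\iota_{n,m}'^*A_n\iota_{n,m}=\T_{n,m}(a_m)\qquad(m\geq n).
\end{equation}
Taking $m=n+1$ gives \eqref{rec}, and density shows that $a$ determines $A$.
Conversely, let $a$ be a corner. Applying $\T_{n,m}$ to \eqref{rec} at level $m$
shows that the equations \eqref{compress} are consistent as $m$ increases, so they
define contractions $A_n$. Since $V_n\iota_{n,m}=\T_n(\iota_{n+1,m})$, the operator
$V_n'^*\T_n(A_{n+1})V_n$ also satisfies \eqref{compress} for $m>n$. It therefore
equals $A_n$, and $A$ is a morphism.

By \eqref{compress}, we have
$\T_{n,m}(a_m)v_{n,m}\xi=\iota_{n,m}'^*A_n\iota_n\xi$, and the norm of this vector
tends to $\|A_n\iota_n\xi\|$. Thus \eqref{iso} says that the morphisms $A^*A$ and $I$
have the same corner, which means that $A^*A=I$. The unitary case follows.
Applying it to the corner $a_n=I$ gives uniqueness of the generated cascade.
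\end{proof}

We call a seed summable or perfect if its cascade is, and for a summable seed we
write $\alpha^v=\alpha^V$. Both properties can be read from the seed itself.

\begin{lem}\label{read}
Let $v$ generate $V$, and let $p_n:K_n\to K_{n+1}$ be the degree one part of $v_n$.
\begin{enumerate}[(i)]
\item We have $H_\infty=0$ if and only if, for every $n$, $p_{m-1}\cdots p_n\to0$
strongly as $m\to\infty$.
\item For a unit vector $\xi\in K_n$, give $N_n,\ldots,N_m$ the joint distribution
of the numbers $1+\#\{i:g_i>\eps_j\}$, $n\leq j\leq m$, in the vector
$v_{n,m}\xi$. Then $v$ is summable if and only if $\sum_{m\geq n}2^{-m}N_m<\infty$
almost surely for all $n$ and $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $\iota_{0,n}(\xi_1\otimes f_1\otimes\cdots\otimes f_{k-1}\otimes\xi_k)$ are
total in $H$. Those with $k\geq2$ are orthogonal to $H_n$, while the projection of
$\iota_n\xi$ onto $H_m$ is $\iota_mp_{m-1}\cdots p_n\xi$. This proves (i).

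The distributions in (ii) are those of the operators $N_m$ in the vector
$\iota_n\xi$, so the condition is necessary. In a normalized vector from the total
set above, $(N_m)_{m\geq n}$ is distributed as the sum of $k$ independent sequences
belonging to $\xi_1,\ldots,\xi_k$. Hence the condition is sufficient.
\end{proof}

{\bf Remark 1:} Summability only limits the speed at which a seed is run. Suppose
that $v_j$ involves only degrees up to $r_j$, where $r_j\geq1$. Choose
$n_0<n_1<\cdots$ with $\sum_j2^{-n_j}r_0\cdots r_j<\infty$. Form the \emph{delayed}
seed that applies $v_j$ at level $n_j$, using $L_j=\ell^2=L_{n_j}$, and that applies
the inclusion of the degree one summand at every other level. It is summable by
Lemma \ref{read}, and it is perfect if $v$ is. At the inserted levels, \eqref{rec}
reads $a_n=a_{n+1}$. Thus delaying two seeds along the same sequence changes
neither the corners between them nor condition \eqref{iso}.

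\begin{thm}\label{finite}
Every cascade is generated by a finite seed.
\end{thm}

\begin{proof}
Let $\xi_1,\xi_2,\ldots$ be dense in $H$. We construct a finite seed with
$K_m\subset H_m$, together with integers $1=R_0\leq R_1\leq\cdots$, such that:
\begin{enumerate}[(a)]
\item for $1\leq j\leq m$, the vector $W_m\xi_j$ is within $1/m$ of a vector
$\zeta_{j,m}\in\T_{0,m}(K_m)$ of degree at most $R_m$;
\item $\|v_m-V_m|_{K_m}\|\leq2^{-m}/R_m$;
\item $v_m$ involves only degrees up to $R_{m+1}/R_m$.
\end{enumerate}
Start with $K_0=0$, and suppose that $K_m$ and $R_m$ have been chosen. The finite
sums of elementary tensors whose gap factors are basis vectors are dense in
$\T_m(H_{m+1})$. Approximate the image under $V_m$ of an orthonormal basis of $K_m$ by
such sums, and apply the Gram--Schmidt process. This gives an isometry $v_m$ that
satisfies (b) and involves only finitely many vectors of $H_{m+1}$. Choose a
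finite-dimensional $K_{m+1}$ containing these vectors, and take $K_{m+1}$ and
$R_{m+1}$ large enough for (c) and for (a) at level $m+1$.

By (c), the range of $v_{n,m}$ has degree at most $R_m/R_n$. Using \eqref{lip} and
(b), we find
$$\|V_{n,m+1}^*v_{n,m+1}-V_{n,m}^*v_{n,m}\|
=\big\|\big(\T_{n,m}(v_m)-\T_{n,m}(V_m|_{K_m})\big)v_{n,m}\big\|\leq2^{-m}/R_n.$$
Hence $\iota_n=\lim_mV_{n,m}^*v_{n,m}$ exists in norm. It is an isometry, and it is
within $2^{1-n}/R_n$ of the inclusion of $K_n$ in $H_n$. Letting $m\to\infty$ in
$$V_nV_{n,m}^*v_{n,m}=\T_n(V_{n+1,m}^*v_{n+1,m})v_n$$
gives \eqref{embed}. Finally, (a) and \eqref{lip} give
$$\|\iota_{0,m}\zeta_{j,m}-\xi_j\|
\leq\|\T_{0,m}(\iota_m)\zeta_{j,m}-\zeta_{j,m}\|+\frac1m
\leq2^{1-m}(\|\xi_j\|+1)+\frac1m.$$
The right side tends to $0$, so $v$ generates $V$.
\end{proof}

Combining these results, we obtain the classification.

\begin{thm}\label{class}
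\
\begin{enumerate}[(i)]
\item Every spatial $E_0$-semigroup that does not consist of automorphisms is cocycle
conjugate to $\alpha^v$ for a summable finite seed $v$.
\item The map $V\mapsto\alpha^V$ is a bijection from the isomorphism classes of
perfect summable cascades onto the cocycle conjugacy classes of $E_0$-semigroups
of type II$_0$. Moreover $G_0(\alpha^V)\cong\Aut(V)$ as topological groups, where
$\Aut(V)$ has the strong topology of $B(H)$.
\item If $v$ and $v'$ are perfect summable seeds, then $\alpha^v$ and $\alpha^{v'}$ are
cocycle conjugate if and only if there is a unitary corner from $v$ to $v'$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Proposition \ref{onto}, Theorem \ref{finite}, and Arveson's
theorem. A spatial product system of index zero either has one-dimensional fibres
or is of type II$_0$. By Theorem \ref{equiv}, $E^V$ is therefore of type II$_0$
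exactly when $V$ is perfect. In that type, pointed and unpointed isomorphism
classes coincide, so Theorem \ref{equiv} gives the bijection and the group
isomorphism in (ii). The topologies agree because the translates of the spaces
$\E[0,t]$ are total in $\E$. Part (iii) now follows from Proposition \ref{corners}.
\end{proof}

{\bf Remark 2:} The simplest examples have $K_n=\C$ and
$v_n1=\sum_{k\geq1}\sqrt{q_{n,k}}\,e^{\otimes(k-1)}$, where $e\in\ell^2$ is a unit
vector and each $q_n$ is a probability distribution. Then $(N_m)$ is a
Galton--Watson process with offspring laws $q_n$, and the corners between two such
seeds are the solutions of
$a_n=\sum_k\sqrt{q_{n,k}q'_{n,k}}\,a_{n+1}^k$ in the closed unit disc.

{\bf Remark 3:} In positive index the cascade is an invariant of the pair $(E,u)$.
It can depend on $u$, since the gauge group need not act transitively on
normalized units (\cite{tsi2}). Two spatial product systems are isomorphic if and
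only if some choice of units gives them isomorphic cascades. Our construction does
not produce type III, although Liebscher has shown in \cite{lie} that the
isomorphism problem for type III reduces to that for type II$_0$.

We turn to the two applications. The first uses the fact that the unitaries of a
cascade may be altered at will.

\begin{thm}\label{deform}
Let $\alpha$ be any $E_0$-semigroup of type II$_0$. There are $E_0$-semigroups
$\alpha^{(s)}$ of type II$_0$, $s\in\R$, with $\alpha^{(0)}$ cocycle conjugate to
$\alpha$, such that:
\begin{enumerate}[(i)]
\item their pointed product systems have the same space $\E$, the same random set,
and the same endomorphisms, and in particular the same gauge group;
\item for $s\neq s'$, the only morphism between their pointed product systems is the
projection onto $\C\Omega$, so $\alpha^{(s)}$ and $\alpha^{(s')}$ are not cocycle
conjugate.
\end{enumerate}
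\end{thm}

\begin{proof}
Let $V$ be the cascade of $\alpha$, and let $v$ be a finite seed generating it. On
$\T_n$ of any space, let $\Gamma_n(t)$ be multiplication by
$e^{it(g_1+\cdots+g_{k-1})}$. It commutes with every $\T_n(A)$. Since $v_n$ is a finite
matrix, the Riemann--Lebesgue lemma provides $c_n>0$ such that
\begin{equation}\label{rl}
\|v_n^*\Gamma_n(t)\T_n(a)v_n-p_n^*ap_n\|\leq2^{-n}
\end{equation}
for all $|t|\geq2^{-n}c_n$ and all contractions $a$ on $K_{n+1}$. Put
$V_n^s=\Gamma_n(sc_n)V_n$ and $v_n^s=\Gamma_n(sc_n)v_n$.

The unitary $W_m^s$ is $W_m$ followed by a unimodular function of the gap variables.
Hence $H_m$, $N_m$, and $D$ do not depend on $s$, the cascade $V^s$ is perfect and
summable, and $v^s$ generates $V^s$. Let $\alpha^{(s)}=\alpha^{V^s}$. Since
$\Gamma_n(t)$ commutes with $\T_n(A_{n+1})$, all the $V^s$ have the same
endomorphisms. If $\eps_m<b-a$, then \eqref{product} shows that $J_m^s$ maps the
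spectral subspace of $\{Z\cap[a,b]=\emptyset\}$ onto the part of $\cS_m$ where no
$[X_i,Y_i]$ meets $(a,b)$. As $J_m^s$ is $J_m$ followed by a unimodular function of the
$X_i$ and $Y_i$, that spectral subspace does not depend on $s$. This proves (i).

Let $a$ be a corner from $v^s$ to $v^{s'}$, so that
$$a_n=v_n^*\Gamma_n\big((s-s')c_n\big)\T_n(a_{n+1})v_n.$$
If $2^{-n}\leq|s-s'|$, then iterating \eqref{rl} gives
$\|a_n\|\leq\|p_{m-1}\cdots p_n\|^2+2^{1-n}$ for all $m>n$. Since $K_n$ is
finite-dimensional, Lemma \ref{read} yields $\|a_n\|\leq2^{1-n}$. But \eqref{rec}
implies $\|a_n\|\leq\|a_{n+1}\|$ for every $n$, so $a=0$. Proposition \ref{corners} and
Theorem \ref{equiv} now give (ii).
\end{proof}

In the second application we design a seed for which \eqref{rec} has prescribed
unitary solutions. We use two known facts. A nonempty locally compact metric space
carries a nonzero Radon measure invariant under its isometry group (\S441 of
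\cite{fremlin}). The isometry group of a locally compact separable metric space is
isomorphic to a closed subgroup of a product $\prod_n(S_\infty\ltimes G_n^{\N})$, with
each $G_n$ locally compact and second countable (Gao and Kechris, \cite{gk}).

\begin{thm}\label{gauge}
Let $G$ be a strongly closed subgroup of the unitary group of a Hilbert space
$K\neq0$. Suppose that there is a total sequence of unit vectors
$\xi_1,\xi_2,\ldots$ in $K$ whose $G$-orbits have locally compact closures. Then there
is an $E_0$-semigroup $\alpha$ of type II$_0$ with $G_0(\alpha)\cong G$ as topological
groups.

In particular, this holds for the isometry group of every locally compact separable
metric space, and for every closed subgroup of $S_\infty$.
\end{thm}

\begin{proof}
Let $M_j$ be the closure of the orbit of $(\xi_1,\ldots,\xi_j)$ in $K^j$. It is locally
compact, and $G$ acts on it by isometries with all orbits dense. Hence it has an
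invariant Radon measure of full support, and for some $\delta_j>0$ all of its closed
balls of radius $\delta_j$ are compact. For $x=(x_1,\ldots,x_j)\in M_j$, let
$\eta_x\in L^2(M_j)$ be the normalized indicator function of the open $\delta_j$-ball
about $x$. The map $x\mapsto\eta_x$ is Borel and equivariant. Put
$$\bK=\C o\oplus K\oplus\bigoplus_{j\geq1,\ l\geq0}K_{j,l},\qquad K_{j,l}=L^2(M_j),$$
where $o$ is a unit vector. Let $\pi$ be the natural strongly continuous
representation of $G$ on $\bK$, fixing $o$.

Choose distinct basis vectors $e$, $e'$, and $e_{j,l,r}$ of $\ell^2$. Define unit
vectors in $\ell^2\otimes\bK$ by
$$F_{j,l}(x)=\frac1{\sqrt{j+2}}\Big(e_{j,l,0}\otimes o+\sum_{r=1}^je_{j,l,r}\otimes x_r
+e_{j,l,j+1}\otimes y\Big),$$
where $y=o$ if $l=0$ and $y=\eta_x\in K_{j,l-1}$ if $l\geq1$. Choose integers
$0\leq s_n\leq n$ taking every nonnegative value infinitely often, and put
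$k_n=1+2^{n+1-s_n}$. Define a seed with all spaces equal to $\bK$ by
\begin{align*}
v_no&=o\otimes e\otimes o,\\
v_n\xi&=2^{-1/2}\,\xi\otimes\big((e'\otimes o)+(e'\otimes o)^{\otimes k_n}\big)&&(\xi\in K),\\
(v_nf)(x)&=f(x)F_{j,l}(x)&&(f\in K_{j,l}).
\end{align*}
In the last line we identify $L^2(M_j;\ell^2\otimes\bK)$ with
$K_{j,l}\otimes\ell^2\otimes\bK$. Different summands use different basis vectors, so
$v_n$ is an isometry. It involves finitely many degrees and has no degree one part.
By Lemma \ref{read} and Remark 1, a delay of $v$ gives an $E_0$-semigroup $\alpha$ of
type II$_0$, and $G_0(\alpha)$ corresponds to the unitary corners from $v$ to itself.

For $g\in G$ we have $v_n\pi(g)=\T_n(\pi(g))v_n$, so the constant sequence $\pi(g)$ is a
unitary corner. By \eqref{compress}, the corresponding automorphism $A^g$ satisfies
$A^g\iota_{0,m}=\iota_{0,m}\T_{0,m}(\pi(g))$. Thus $g\mapsto A^g$ is a continuous
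homomorphism. It is a topological embedding because $g=\iota_0^*A^g\iota_0|_K$. It
remains to show that every unitary corner $a$ arises in this way.

Since $\T_n(a_{n+1})$ does not act on gaps, \eqref{rec} shows that each $a_n$ preserves
every summand of $\bK$. Its blocks $z_n$ on $\C o$ and $U_n$ on $K$ satisfy
$$z_n=z_{n+1}^2,\qquad U_n=\tfrac12z_{n+1}(1+z_{s_n})U_{n+1}.$$
If some $z_s\neq1$, then $|1+z_s|<2$, and this factor occurs infinitely often. All the
$U_n$ then vanish, which contradicts \eqref{iso} for $\xi\in K$. Hence $z_n=1$, and
$U_n=U$ does not depend on $n$.

We show by induction on $l$ that the block $b_n$ of $a_n$ on $K_{j,l}$ does not depend
on $n$. Put $F=F_{j,l}$ and $F'(x)=(I\otimes a_{n+1})F(x)$. By the previous paragraph
and the inductive hypothesis, $F'$ does not depend on $n$. If $R$ and $R'$ denote
multiplication by $F$ and $F'$, then \eqref{rec} reads
$$b_n=R^*(b_{n+1}\otimes I)R'.$$
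Both $F$ and $F'$ take values in the closed set $\Sigma$ of vectors of norm at most one
whose inner product with $e_{j,l,0}\otimes o$ is $(j+2)^{-1/2}$. Distinct points
$p,q\in\Sigma$ satisfy $|(p,q)|<1$. For a Borel set $O\subset\Sigma$, let $P(O)$ and
$P'(O)$ be multiplication by the indicator functions of $F^{-1}(O)$ and
$F'^{-1}(O)$. If $O$ and $O'$ lie within $\delta$ of $p$ and $q$ respectively, then
$$\|P(O)b_nP'(O')\|\leq\big(|(p,q)|+2\delta\big)\,\|P(O)b_{n+1}P'(O')\|.$$
When the constant is less than one, iteration gives $P(O)b_nP'(O')=0$. By taking fine
finite partitions, we get the same conclusion for any disjoint compact sets $O$ and
$O'$. By inner regularity it holds for any disjoint Borel sets. Thus
\begin{equation}\label{inter}
P(O)b_n=b_nP'(O)\quad\text{for all Borel sets }O\subset\Sigma.
\end{equation}
Integrating the coordinate functions on $\Sigma$, we obtain $Rb_n=(b_n\otimes I)R'$ for
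every $n$. Therefore $b_n=R^*Rb_{n+1}=b_{n+1}$, which completes the induction.

We have shown that $a_n=a$ is constant and that $v_na=\T_n(a)v_n$. Condition
\eqref{iso} now says that $a$ is an isometry. The same argument applies to the
adjoint corner, so $a$ is unitary. Since $F$ is injective and Borel, $F(M_j)$ is a
Borel set, and \eqref{inter} gives $F'(x)\in F(M_j)$ for almost every $x$. In particular
$(Ux_1,\ldots,Ux_j)\in M_j$ for almost every $x$, hence for every $x$ by continuity.
Taking $x=(\xi_1,\ldots,\xi_j)$ and letting $j$ vary, we see that $U$ is a strong limit
of elements of $G$. Hence $U\in G$.

Replacing $a$ by the unitary corner $\pi(U)^*a$, we may assume that $U=I$. Then
$F'(x)=F(x')$ forces $x'=x$, so $F'=F$ almost everywhere, for all $j$ and $l$. By
\eqref{inter} and the injectivity of $F$, the block of $a$ on $K_{j,l}$ commutes with
$L^\infty(M_j)$, so it is a multiplication operator. The equation
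$F'_{j,l+1}=F_{j,l+1}$ says that this operator fixes $\eta_x$ for almost every $x$.
Countably many of the corresponding balls cover $M_j$, so the operator is the identity.
Thus $a=I$, and the first assertion is proved.

For the last assertion, consider the class of Polish groups having a representation as
in the hypothesis. It contains every second countable locally compact group. Indeed,
the regular representation is a topological embedding, and since its coefficients
vanish at infinity, the orbit of a unit vector has compact closed balls of radius one.
The class is closed under passing to closed subgroups, and direct sums show that it is
closed under countable products. It is also closed under
$G\mapsto S_\infty\ltimes G^{\N}$: in the representation on $\bigoplus_{\N}K$, the orbit
of a unit vector in one summand is a union of copies of its $G$-orbit at mutual distance
$\sqrt2$. The class therefore contains $S_\infty$ and, by the theorem of Gao and Kechris,
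all the isometry groups in the statement.
\end{proof}

\end{document}
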